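\documentclass{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Pn}{$\rm P_{nai}$}
\newcommand{\Pa}{$\rm P_{ap}$}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}

\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\begin{document}

\title{Free Burnside Groups of Large Odd Exponent are $C^*$-selfless}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the reduced $C^*$-algebra of a non-cyclic free Burnside group of sufficiently large odd exponent is selfless. In particular, it has stable rank one and strict comparison. We also show that the Tarski number of such a group equals $6$.
\end{abstract}

\maketitle

\section{Introduction}

Consider a non-trivial countable group $G$, its left regular representation $\lambda$ on $\ell^2(G)$, and its reduced $C^*$-algebra $\A=C^*_r(G)$ with the canonical trace $\tau$. For a free ultrafilter $\omega$, write $(\A^\omega,\tau^\omega)$ for the norm ultrapower. Following Robert \cite{Ro}, the algebra $\A$ is called {\it selfless} if, for some $\omega$, there is a trace-preserving embedding of the reduced free product
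$$(\A,\tau)*(\A,\tau)\longrightarrow(\A^\omega,\tau^\omega)$$
that restricts to the diagonal embedding on the first factor. The group $G$ is then called {\it $C^*$-selfless}.

Selflessness has strong consequences \cite[Thm. 3.1]{Ro}. The algebra $\A$ is simple, and $\tau$ is its only normalized $2$-quasitrace. It has {\it stable rank one}, that is, its invertible elements are dense. It also has {\it strict comparison}: if $a,b$ are positive matrices over $\A$ and $\lim_j\tau(a^{1/j})<\lim_j\tau(b^{1/j})$, then $a$ is a norm limit of elements $x^*bx$.

Stable rank one was proved for free groups by Dykema, Haagerup and R{\o}rdam \cite{DHR}, and for $C^*$-simple acylindrically hyperbolic groups by Gerasimova and Osin \cite{GO}. Strict comparison remained unknown even for free groups until Amrutam, Gao, Kunnawalkam Elayavalli and Patchell \cite{AGKP} showed them to be $C^*$-selfless. Further examples include groups with a topologically free extreme boundary \cite{Oz}, $C^*$-simple acylindrically hyperbolic groups \cite{Oz,Ya}, $C^*$-simple linear groups \cite{Vi}, and certain lacunary hyperbolic groups \cite{AF}. Whether every $C^*$-simple group is $C^*$-selfless is an open problem, see \cite[Problem XCI]{STW} and \cite{Vi,Bell}.

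We solve this problem for the {\it free Burnside groups} $B(m,n)$ of large odd exponent $n$. Here $B(m,n)$ is the quotient of the free group of rank $m$ by the subgroup generated by all $n$-th powers. Olshanskii and Osin \cite{OO} proved that these groups are $C^*$-simple; another proof appears in \cite{BKKO}. They are a natural test case. They have no free subgroups, which rules out the usual ping-pong arguments. They also satisfy a law, which rules out the approximation of $G*{\mathbb Z}$ by $G$ used in \cite{AGKP}.

Our starting point is the work of Arzhantseva and Minasyan \cite{AM} on relatively hyperbolic groups. They deduce $C^*$-simplicity from property \Pn{} of Bekka, Cowling and de la Harpe \cite{BCH}: given finitely many non-trivial elements, a single element of infinite order generates a free product with each of them. No torsion group has this property. It turns out, however, that very few words of the free product are needed, and that these can be chosen to contain no large powers. Call a word {\it $p$-aperiodic} if it has no non-empty subword of the form $U^p$.

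\begin{defn}
A non-trivial group $G$ has {\it property \Pa} if for every finite subset $F\subset G\setminus\{1\}$ and every $k\ge1$ there exist $t_1,\dots,t_k\in G$ such that, for each $f\in F$,
\begin{equation}\label{eq:word}
B_1f_1B_2f_2\cdots f_{s-1}B_s\ne1
\end{equation}
whenever $B_1\dots B_s$ is a non-empty $10$-aperiodic word in the formal letters $t_1^{\pm1},\dots,t_k^{\pm1}$, each $f_j$ belongs to $\{1,f,f^{-1}\}$, and $f_j\ne1$ if $B_{j+1}=B_j^{-1}$.
\end{defn}

Our main result is the following.

\begin{thm}\label{thm:main}
There is $n_0$ such that $B(m,n)$ has property \Pa{} for every odd $n\ge n_0$ and every finite or countable rank $m\ge2$.
\end{thm}

Recall that the {\it Tarski number} of $G$ is the least value of $p+q$ for which there are pairwise disjoint sets $P_1,\dots,P_{p+q}\subset G$ and elements $g_i\in G$ with $G=\bigcup_{i\le p}g_iP_i=\bigcup_{i>p}g_iP_i$.

\begin{thm}\label{thm:crit}
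A countable group with property \Pa{} is $C^*$-selfless, and its Tarski number is at most $6$.
\end{thm}

\begin{cor}\label{cor:main}
Let $m$ and $n$ be as in Theorem \ref{thm:main}. Then
\begin{itemize}
\item[(i)] $C^*_r(B(m,n))$ is selfless;
\item[(ii)] $C^*_r(B(m,n))$ has stable rank one, strict comparison, and a unique normalized $2$-quasitrace;
\item[(iii)] the Tarski number of $B(m,n)$ equals $6$.
\end{itemize}
\end{cor}

\begin{proof}
The two theorems give (i) and the upper bound in (iii). Assertion (ii) follows from (i) by \cite[Thm. 3.1]{Ro}. The Tarski number of a torsion group is at least $6$ by \cite{CGH}.
\end{proof}

To our knowledge, neither stable rank one nor strict comparison was previously known for any infinite free Burnside group. For the Tarski number, Ceccherini-Silberstein, Grigorchuk and de la Harpe \cite{CGH} obtained the bounds $6$ and $14$ for odd $n\ge665$. The first groups with Tarski number $6$ were found by Ershov, Golan and Sapir \cite{EGS}. We do not estimate $n_0$ or treat even exponents, and the problem for general $C^*$-simple groups remains open.

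The proof of Theorem \ref{thm:main} follows the scheme of \cite{AM}. There, a hypothetical relation gives a cycle, and in a minimal subcycle the long components are isolated. This contradicts Osin's linear bound on the total length of isolated components. That bound is not available in $B(m,n)$, and our principal task is to prove a substitute for it (Lemma \ref{lem:key}), with long aperiodic words in place of high powers. The non-triviality of aperiodic words in the free generators goes back to Novikov and Adian, see \cite{Ad}. The additional difficulty in \eqref{eq:word} is that $f$ is arbitrary, so a word representing it may contain half of a defining relator.

The operator-algebraic step in Theorem \ref{thm:crit} is due to Ozawa \cite{Oz}. What we add is a construction of the required operators from aperiodic words alone.

\section{Free Burnside groups and aperiodic words}

Let $2\le m<\infty$ and let $n$ be odd and sufficiently large. We use Olshanskii's presentation \cite[\S\S18--19]{Ol}
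$$B(m,n)=\langle a_1,\dots,a_m\mid A^n=1,\ A\in{\mathcal X}\rangle .$$
The words $A\in\mathcal X$ are called {\it periods}. A cell $\Pi$ with label $A^n$ has rank $|A|$ and perimeter $|\partial\Pi|=n|A|$. The theory in \cite{Ol} involves positive parameters which are chosen successively, each sufficiently small. We may therefore assume that the parameters $\alpha,\beta,\gamma,\zeta$ and $1/n$ are less than $10^{-7}$.

All diagrams are disc diagrams over this presentation, $0$-refined as in \cite[\S11]{Ol}. Thus they may contain auxiliary edges of length zero and auxiliary cells with freely trivial labels. The words {\it edge} and {\it cell} will never refer to auxiliary ones. Each edge of the contour $\partial\Delta$ is joined by a strip of auxiliary cells to exactly one other edge, which lies on $\partial\Delta$ or on a cell. These two edges are called {\it adjacent}. Strips do not cross, and adjacent edges of $\partial\Delta$ have mutually inverse labels.

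Every word that is trivial in $B(m,n)$ labels the contour of a {\it reduced} diagram, and subdiagrams of reduced diagrams are reduced. A {\it section} is a subpath of the contour. A {\it contiguity subdiagram} of a cell $\Pi$ to a section is a subdiagram of a certain kind, not containing $\Pi$, with contour $rpyp'$, where $r$ is an arc of $\Pi$ and $y$ is a subpath of the section. Certain sections are called {\it smooth}; we count empty sections among them. Everything that we need about these notions is contained in the next statement.

\begin{lem}[\cite{Ol}, Lemmas 15.1, 15.3, 15.8, 19.4, Cor. 16.1, Thm. 17.1]\label{lem:Ol}
Let $\Delta$ be a reduced diagram.
\begin{enumerate}
\item[(a)] A section of a subdiagram $\Gamma$ is smooth in $\Gamma$ if it is a subpath of a smooth section of $\Delta$, or an arc of a cell not contained in $\Gamma$.
\item[(b)] If $\partial\Delta=qx$ and $q$ is smooth, then $(1-\beta)|q|\le|x|$.
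\item[(c)] If $rpyp'$ is the contour of a contiguity subdiagram of $\Pi$ to a section, then $|p|,|p'|<\zeta|\partial\Pi|$. If the section is smooth, then $|r|<(\frac12+\alpha)|\partial\Pi|$.
\item[(d)] Suppose that $\Delta$ has a cell and that $\partial\Delta$ is divided into at most four sections. Then some cell $\Pi$ has disjoint contiguity subdiagrams to these sections, at most one to each, whose arcs on $\Pi$ have total length greater than $(1-\gamma)|\partial\Pi|$.
\end{enumerate}
\end{lem}

We shall use aperiodic words with small overlaps. Such words are a standard tool for Burnside groups (compare \cite{Ol,So}); here is a short construction.

\begin{lem}\label{lem:blocks}
For every $k$ there are arbitrarily large multiples $L$ of $40$, and positive words $t_1,\dots,t_k$ of length $L$ in $a_1,a_2$, such that
\begin{enumerate}
\item[(a)] a word of length at least $L/20$ has at most one occurrence in the words $t_1^{\pm1},\dots,t_k^{\pm1}$ taken together;
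\item[(b)] each $t_i$ is $40$-aperiodic.
\end{enumerate}
\end{lem}

\begin{proof}
The Thue--Morse word in $a_1,a_2$ is $3$-aperiodic. In particular it is not eventually periodic, so for $l\ge40k$ it has distinct subwords $V_1,\dots,V_{40k}$ of length $l$. Call the words $a_1^4a_2V_ja_2$ {\it units}. Let each $t_i$ be a product of $40$ units, every unit being used once. Then $L=40(l+6)$.

The word $a_1^4$ occurs only at the beginnings of units, so each unit occurs exactly once. A subword of $t_i$ of length $2(l+6)$ contains a whole unit. This proves (a).

Suppose that $U^{40}$ occurs in $t_i$, with $U$ non-empty. Then $U^{39}$ occurs twice, so $39|U|<2(l+6)$ and $U^{40}$ meets at most four units. It has fewer than $3|U|$ letters in each $V_j$. Hence $40|U|<12|U|+24$, which is impossible.
\end{proof}

The last lemma of this section is a variant of the list version of Thue's theorem \cite{GPZ}. We prove it by the counting method of \cite{Ros}. A similar count was applied to the growth of Burnside groups in \cite{Cou}.

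\begin{lem}\label{lem:thue}
Let $\mathcal W$ be a non-empty set of words over a finite alphabet, closed under taking prefixes. Suppose that every word in $\mathcal W$ has at least two one-letter extensions in $\mathcal W$. Then $\mathcal W$ contains $5$-aperiodic words of every length.
\end{lem}

\begin{proof}
Let $w_N$ be the number of $5$-aperiodic words of length $N$ in $\mathcal W$, so $w_0=1$. We show by induction that $w_{N+1}\ge\frac32w_N$. These words have at least $2w_N$ one-letter extensions in $\mathcal W$. An extension that is not $5$-aperiodic ends in $U^5$, with $|U|=j\ge1$. It is determined by $j$ and by its prefix of length $N+1-4j$. Therefore
$$w_{N+1}\ge2w_N-\sum_{j\ge1}\Big(\frac23\Big)^{4j-1}w_N=\Big(2-\frac{24}{65}\Big)w_N\ge\frac32\,w_N. \qedhere$$
\end{proof}

\section{Proof of the main result}

A finite subset of a free Burnside group lies in a free Burnside subgroup of finite rank. So in this section we take $G=B(m,n)$ with $m$ finite. Fix a finite set $F\subset G\setminus\{1\}$ and an integer $k$. Choose $D\ge1$ such that all elements of $F$ have length at most $D$. Take $t_1,\dots,t_k$ from Lemma \ref{lem:blocks} with $L\ge1000D$, and call the words $t_i^{\pm1}$ {\it blocks}.

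Consider a word, or a labelled path, with a factorization
$$x=g_0h_1g_1\cdots h_sg_s,\qquad s\ge0,$$
in which each $h_j$ is a specified non-empty subword of a block $B_j$. The $h_j$ are the {\it segments} of $x$. The $g_j$, which may be empty, are its {\it gaps}. For $0<j<s$, let $o_j$ be the number of letters of $B_j$ after $h_j$ plus the number of letters of $B_{j+1}$ before $h_{j+1}$. We call $x$ a {\it chain} if either $s\le2$, or both of the following hold:
\begin{enumerate}
\item[(C1)] $B_1\dots B_s$ is $10$-aperiodic as a word in the letters $t_i^{\pm1}$;
\item[(C2)] $|g_j|\le D$ and $o_j+6|g_j|\le L/5$ for $0<j<s$.
\end{enumerate}
Nothing is required of $g_0$ and $g_s$. Thus a subpath of a chain is a chain, and it remains one when its end gaps are extended arbitrarily.

For a subpath $y$ of $x$, let $|y|_h$ and $|y|_g$ denote the numbers of its edges that lie in segments and in gaps. By (C2), each segment $h_j$ with $1<j<s$ has length at least $3L/5\ge600D$. A subpath $y$ of $h_1g_1\cdots h_s$ which contains exactly $i\ge1$ of these segments meets at most $i+1$ gaps. Hence, for subpaths $y$ of $h_1g_1\cdots h_s$,
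\begin{equation}\label{eq:sparse}
|y|_h>100\,|y|_g+100\quad\mbox{if $y$ contains some $h_j$ with $1<j<s$.}
\end{equation}
If $s\ge2$ and $y$ contains no such segment, then $y$ lies in some $h_jg_jh_{j+1}$.

A chain on the contour of a diagram is {\it unfolded} if no two of its segment edges are adjacent. This property passes to subdiagrams. The next lemma is our replacement for the bound on isolated components.

\begin{lem}\label{lem:key}
Let $\Delta$ be a reduced diagram with contour $qx$, where $q$ is smooth and $x$ is an unfolded chain with $s$ segments. Let $u(\Delta)$ be the number of segment edges of $x$ that are not adjacent to edges of $q$. Then
$$u(\Delta)\le\kappa\,|x|_g,\quad\mbox{where }\kappa=\min\{s,3\}.$$
\end{lem}

\begin{proof}
We may assume $s\ge1$, and we use induction on the number of cells. If there are no cells, then each edge counted by $u(\Delta)$ is adjacent to a gap edge, so $u(\Delta)\le|x|_g$. Suppose now that $\Delta$ has a cell.

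\smallskip
{\it Step 1. Let $\Gamma$ be a reduced diagram with fewer cells than $\Delta$ and with contour $rx'$. Suppose that $r$ is smooth and labelled by a subword of a power of a period $A$, and that $x'$ is an unfolded chain. Then at most $1000|A|$ segment edges of $x'$ are adjacent to edges of $r$.}

In this step $h_j$ and $B_j$ refer to $x'$. Call the segment edges in question {\it matched}, and suppose that there are more than $1000|A|$ of them. The strips of two consecutive matched edges bound a subdiagram with contour $r'y'$, where $r'\subset r$, $y'\subset x'$, and $y'$ has no matched edges. The induction hypothesis and Lemma \ref{lem:Ol}(a,b) give
\begin{equation}\label{eq:between}
|y'|_h\le3|y'|_g,\qquad |r'|\le2|y'|\le8|y'|_g .
\end{equation}
If the two edges lie in the same segment, then $y'$ and $r'$ are empty. So the matched edges of $h_j$ form a subpath, whose label is also read along a subpath $I_j$ of $r^{-1}$. By Lemma \ref{lem:blocks}(b), $|I_j|<40|A|$. In particular, at least three of the $I_j$ are non-empty, and $x'$ satisfies (C1) and (C2).

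By \eqref{eq:sparse} and \eqref{eq:between}, no $y'$ contains a whole segment. Hence the non-empty $I_j$ have consecutive indices $j_0,\dots,j_1$, and successive ones are separated by at most $8D$ edges. For $j_0<j<j_1$, the label of $I_j$ is the block $B_j$ with at most $L/5+3D\le L/4$ letters removed at each end. Thus $|I_j|\ge L/2$, and consequently $L<80|A|$.

Let $J$ be the subpath of $r^{-1}$ from the beginning of $I_{j_0+1}$ to the end of $I_{j_1-1}$. Then $|J|>920|A|$. Identify $J$ with the interval $[0,|J|]$. For $j_0<j<j_1$, let the {\it centre} $z_j\in I_j$ be the point corresponding to the midpoint of $B_j$.

Suppose that $z'=z_j\pm|A|$ lies in $[L,|J|-L]$. By periodicity, the interval of length $L/4$ with midpoint $z'$ is labelled by the central quarter of $B_j$. This interval shares a subpath of length at least $(L/4-8D)/2\ge L/20$ with some $I_{j'}\subset J$. Lemma \ref{lem:blocks}(a) now gives $B_{j'}=B_j$ and $z_{j'}=z'$.

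Successive centres are at most $2L$ apart, so there is a centre $z\in[L,3L]$. We have $z+10|A|\le|J|-L$. Consider the ten intervals
$$[\,z+i|A|,\ z+(i+1)|A|\,),\qquad 0\le i\le9 .$$
By the preceding paragraph, translation by $|A|$ maps the centres in one of them bijectively onto the centres in the next, preserving their order and their blocks. So the sequence of blocks of $x'$ contains a tenth power, contrary to (C1).

\smallskip
{\it Step 2. We find a cell whose perimeter is controlled by gap edges.}

If $s\ne2$, divide $x$ into the three sections $g_0$, $h_1g_1\cdots h_s$ and $g_s$. If $s=2$, divide it into the two sections $g_0h_1g_1$ and $h_2g_2$. Apply Lemma \ref{lem:Ol}(d) to these sections and $q$. Let $\Pi$ be the resulting cell, and put $P=|\partial\Pi|=n|A|$ and $\sigma=10^{-3}$.

Let $rpyp'$ be the contour of one of the resulting contiguity subdiagrams to a section of $x$. Treating $p$ and $p'$ as parts of gaps, we obtain an unfolded chain $pyp'$. Let $\kappa'\le\kappa$ be the minimum of $3$ and the number of its segments. The induction hypothesis, Step 1 and Lemma \ref{lem:Ol}(a,c) yield
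$$|y|_h\le\kappa'(|y|_g+2\zeta P)+1000P/n\le\kappa'|y|_g+\sigma P/2 .$$
We claim that
\begin{equation}\label{eq:arc}
|y|_h\le(\kappa-1)|y|_g+\sigma P .
\end{equation}
This is clear if $\kappa'<\kappa$, which is always the case when $s=2$. If $\kappa'=\kappa=1$, then $y\subset h_1$ and $|y|_g=0$. If $\kappa'=\kappa=3$, then \eqref{eq:sparse} gives $3|y|_g\le|y|_h/2$, whence $|y|_h\le\sigma P$. So \eqref{eq:arc} holds in all cases.

Let $c$ and $d$ be the sums of $|y|_h$ and of $|y|_g$ over these subdiagrams, of which there are at most three. Their arcs on $\Pi$ have total length greater than $(\frac12-\alpha-\gamma)P$, because $q$ is smooth. By \eqref{eq:arc} and Lemma \ref{lem:Ol}(b),
\begin{equation}\label{eq:cd}
c\le(\kappa-1)d+3\sigma P,\qquad c+d\ge(1-\beta)(\tfrac12-\alpha-\gamma)P-6\zeta P>0.49P .
\end{equation}
It follows that $d>P/7$, and hence
\begin{equation}\label{eq:d}
\sigma P<d/100,\qquad c<3d .
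\end{equation}

\smallskip
{\it Step 3. We remove the cell.}

Delete $\Pi$ and all the contiguity subdiagrams supplied by Lemma \ref{lem:Ol}(d). There remain at most four subdiagrams $\Delta_i$. Each is bounded by a subpath of $\partial\Delta$ and a {\it new path}, made of two sides of contiguity subdiagrams and an arc of $\Pi$. The new paths have total length less than $(\gamma+8\zeta)P<\sigma P$. Declare their edges to be gap edges. Then $\partial\Delta_i=q_ix_i$, where $q_i$ is a possibly empty subpath of $q$.

Let us check that each $x_i$ is a chain with at most $s$ segments. This is evident when $x_i$ is a subpath of $x$ with a new path attached at one end. The only other case arises when there is no contiguity subdiagram to $q$. Then one $x_i$ is obtained from $x$ by replacing a subpath $y$, running from the first contiguity arc to the last one, by a new path. Since $d>0$, the path $y$ contains a gap edge. So no segment is split in two, and there is nothing more to check if $s\le2$.

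Let $s\ge3$. If there is a contiguity subdiagram to $g_0$ or to $g_s$, then the new path becomes part of an end gap, and $x_i$ is a chain. Otherwise $y$ is a single contiguity arc in $h_1g_1\cdots h_s$, with $|y|_h=c<3d=3|y|_g$. By \eqref{eq:sparse}, it contains none of $h_2,\dots,h_{s-1}$ and lies in some $h_jg_jh_{j+1}$. If it contains $h_1$ or $h_s$, the new path again becomes part of an end gap. If not, then by \eqref{eq:d} the replacement decreases $|g_j|$ by at least $d/2$ and increases $o_j$ by less than $3d$. Thus (C2) is preserved, and so is (C1).

The chains $x_i$ are unfolded, and each $\Delta_i$ has fewer cells than $\Delta$. By induction, \eqref{eq:cd} and \eqref{eq:d},
$$u(\Delta)\le c+\sum_iu(\Delta_i)\le c+\kappa(|x|_g-d+\sigma P)\le\kappa|x|_g-d+6\sigma P\le\kappa|x|_g. \qedhere$$
\end{proof}

As in \cite{AM}, we apply the estimate to a minimal subcycle.

\begin{lem}\label{lem:loop}
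Suppose that a chain $x=h_1g_1\cdots g_{s-1}h_s$, with $s\ge1$, represents $1$ in $G$. Then $s\ge2$, and for some $j$ there are a non-empty suffix $Y$ of $h_j$ and a non-empty prefix $Z$ of $h_{j+1}$ such that
$$Yg_jZ=_G1\quad\mbox{and}\quad|Y|+|Z|\le3|g_j|+2 .$$
\end{lem}

\begin{proof}
Take a reduced diagram with contour $x$. If $x$ is unfolded, put $x'=x$. Lemma \ref{lem:key}, with $q$ empty, gives $|x'|_h\le3|x'|_g$. In particular, $s\ge2$.

Otherwise choose a shortest subpath $x'=eye'$ of $x$ such that $e$ and $e'$ are adjacent segment edges. Then $y$ is an unfolded chain bounding a subdiagram, so $|y|_h\le3|y|_g$. If $e$ and $e'$ were in the same segment, $y$ would be empty and a block would contain two mutually inverse letters. This is impossible.

In both cases $x'$ represents $1$, begins and ends in different segments, and satisfies $|x'|_h\le3|x'|_g+2$. By \eqref{eq:sparse}, these two segments are consecutive.
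\end{proof}

\begin{lem}\label{lem:junction}
Let $B,B'$ be blocks and let $g$ be a word of length at most $D$, with $g\ne_G1$ if $B'=B^{-1}$. Suppose that $YgZ=_G1$ for a non-empty suffix $Y$ of $B$ and a non-empty prefix $Z$ of $B'$. Then $|Y|+|Z|\le L/5$.
\end{lem}

\begin{proof}
First observe that subwords $Y_1,Z_1$ of blocks with $Y_1Z_1=_G1$ are mutually inverse as words. Indeed, if one of them is empty, then so is the other, by Lemma \ref{lem:loop}. If neither is empty, the same lemma shows that the last letter of $Y_1$ and the first letter of $Z_1$ have trivial product. These letters are then mutually inverse, as one sees in the abelianization of $G$. Cancel them and repeat.

By Lemma \ref{lem:loop} we can write $Y=Y_1Y_0$ and $Z=Z_0Z_1$, where $Y_0gZ_0=_G1$ and $|Y_0|+|Z_0|\le3D+2$. Then $Z_1$ is the word $Y_1^{-1}$. It occurs in $B'$ after the prefix $Z_0$, and in $B^{-1}$ after the prefix $Y_0^{-1}$. If $|Z_1|\ge L/20$, Lemma \ref{lem:blocks}(a) gives $B'=B^{-1}$ and $Z_0=Y_0^{-1}$. Hence $g=_G1$, which was excluded. Therefore $|Y|+|Z|<L/10+3D+2\le L/5$.
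\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that a product as in \eqref{eq:word} equals $1$. Represent each $f_j$ by a word $g_j$ of length at most $D$. For each $j$, consider the pairs consisting of a non-empty suffix $Y$ of $B_j$ and a non-empty prefix $Z$ of $B_{j+1}$ with $Yg_jZ=_G1$. If such pairs exist, choose one with $|Y|+|Z|$ maximal and delete the subword $Yg_jZ$.

By Lemma \ref{lem:junction}, the deleted subwords are disjoint and a non-empty part of every block survives. At each junction, either the gap is now empty and $o_j\le L/5$, or the gap has length at most $D$ and $o_j=0$. So the remaining word is a chain, and it represents $1$.

Lemma \ref{lem:loop} provides a trivial subword at some junction of this chain. If nothing was deleted there, this contradicts the absence of pairs $(Y,Z)$. If something was deleted, it contradicts the maximality of the chosen pair.
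\end{proof}

\section{Selflessness and Tarski numbers}

Throughout this section $G$ is a countable group with property \Pa. Given a non-empty finite set $F\subset G\setminus\{1\}$ and $k\ge1$, choose $t_1,\dots,t_k$ as in the definition.

An {\it arrow} is a pair $e=(v,b)$, where $v\in G$ and $b$ is one of the $2k$ formal letters $t_i^{\pm1}$. It has {\it tail} $e_-=v$, {\it head} $e_+=bv$, {\it label} $b$ and {\it reverse} $\bar e=(bv,b^{-1})$. Fix $f\in F$. Two distinct arrows $e,e'$ are {\it $f$-connected} if $e'_+\in\{e_+,fe_+,f^{-1}e_+\}$. An arrow of a set $\E$ is {\it isolated} in $\E$ if it is not $f$-connected to any other arrow of $\E$.

\begin{lem}\label{lem:isolated}
Let $\E$ be a non-empty finite set of arrows in which every tail is shared by at least three arrows. Then $\E$ contains an isolated arrow.
\end{lem}

\begin{proof}
Suppose not. For each $e\in\E$ choose an arrow $e^*\in\E$ that is $f$-connected to $e$. Fix a tail $v_0$ of an arrow of $\E$, and consider the sequences $e_1,\dots,e_N$ in $\E$ such that
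$$(e_1)_-=v_0,\qquad (e_{i+1})_-=(e_i^*)_-,\qquad e_{i+1}\ne e_i^* .$$
Such a sequence is determined by its labels $b_1,\dots,b_N$, and it can be extended in at least two ways. By Lemma \ref{lem:thue}, there is one with $N>|\E|$ for which $b_1\dots b_N$ is $5$-aperiodic.

Write $e_i^*=(v_i,c_i)$. Then $v_i=c_i^{-1}f_ib_iv_{i-1}$ for some $f_i\in\{1,f,f^{-1}\}$. There are $i<j$ with $v_i=v_j$, and so
\begin{equation}\label{eq:cycle}
(c_j^{-1}f_jb_j)\cdots(c_{i+1}^{-1}f_{i+1}b_{i+1})=1 .
\end{equation}
If $f_l=1$, then $c_l\ne b_l$ because $e_l^*\ne e_l$. Also $b_{l+1}\ne c_l$ because $e_{l+1}\ne e_l^*$. Finally, the word $c_j^{-1}b_j\dots c_{i+1}^{-1}b_{i+1}$ is $10$-aperiodic. Indeed, taking every second letter of a subword $U^{10}=(U^2)^5$ would give a fifth power in $b_j\dots b_{i+1}$. Thus \eqref{eq:cycle} contradicts \eqref{eq:word}.
\end{proof}

\begin{lem}\label{lem:orient}
There is a set $\OO_f$ of arrows such that
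\begin{enumerate}
\item[(a)] no two arrows of $\OO_f$ are $f$-connected or reverse to each other;
\item[(b)] each $v\in G$ is the tail of at most three arrows outside $\OO_f$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with a finite set of arrows closed under reversal, and repeat the following operation. Let $\E$ consist of those remaining arrows whose tail is shared by at least three remaining arrows. If $\E$ is empty, stop. Otherwise use Lemma \ref{lem:isolated} to select an arrow $e$ isolated in $\E$, and remove both $e$ and $\bar e$.

The sets $\E$ decrease during this process, so the selected arrows satisfy (a). In particular, their heads are distinct. At the end, each $v$ is the tail of at most two remaining arrows, and of at most one reverse of a selected arrow. Hence (b) holds within the initial finite set. Conditions (a) and (b) are local, so the lemma follows by compactness.
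\end{proof}

The next lemma is Ozawa's criterion from \cite{Oz}, in the form that we need. We recall the argument.

\begin{lem}\label{lem:Oz}
Let $\A=C^*_r(G)$. Suppose that $T\in B(\ell^2(G))^\omega$ satisfies $T+T^*\in\A^\omega$ and $T^*aT=\tau(a)1$ for all $a\in\A$. Then $\A$ is selfless.
\end{lem}

\begin{proof}
Let $S$ be the unilateral shift and $\varphi$ the vacuum state on $C^*(S)$. The reduced free product $(\A,\tau)*(C^*(S),\varphi)$ is the Toeplitz--Pimsner algebra of the correspondence $L^2(\A,\tau)\otimes\A$, see \cite[\S\S4.6--4.8]{BO}. By \cite[Thm. 3.4]{Pi}, it is the universal $C^*$-algebra generated by a unital copy of $\A$ and an element $S$ with $S^*aS=\tau(a)1$. So it admits a $*$-homomorphism to $B(\ell^2(G))^\omega$ that is diagonal on $\A$ and sends $S$ to $T$.

By \cite{BD}, the subalgebra generated by $\A$ and $S+S^*$ is the reduced free product ${\mathcal B}=\A*C([-2,2])$, where the second factor carries the semicircle law. By restriction we get a unital $*$-homomorphism $\pi\colon{\mathcal B}\to\A^\omega$. The algebra $\A$ contains a unitary of trace zero, and $C([-2,2])$ contains a Haar unitary $w$. By Avitzour's theorem \cite{Av}, $\mathcal B$ is therefore simple with a unique trace. Hence $\pi$ is injective and preserves the trace. Finally, $\A$ and $w\A w^*$ are free in $\mathcal B$ and generate a copy of $(\A,\tau)*(\A,\tau)$.
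\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Given $F$ and $k$, put $\OO=\bigcap_{f\in F}\OO_f$. Each $v\in G$ is the tail of at most $3|F|$ arrows outside $\OO$. Define operators on $\ell^2(G)$ by
$$X=\frac1{\sqrt{2k}}\sum_{i=1}^k\big(\lambda(t_i)+\lambda(t_i)^*\big),\qquad
T\delta_v=\frac1{\sqrt{2k}}\sum_{e\in\OO,\ e_-=v}\delta_{e_+}.$$
Distinct arrows of $\OO$ have distinct heads. Hence $T^*T$ is diagonal, with entries between $1-3|F|/(2k)$ and $1$. By Lemma \ref{lem:orient}(a), $T^*\lambda(f)T=0$ for every $f\in F$.

The operator $\sqrt{2k}\,(X-T-T^*)$ is the adjacency operator of the set of arrows $e$ such that neither $e$ nor $\bar e$ belongs to $\OO$. Its matrix is symmetric and non-negative, with row sums at most $3|F|$. Thus
$$\|X-T-T^*\|\le\frac{3|F|}{\sqrt{2k}} .$$
Take an increasing sequence of finite sets $F_j$ exhausting $G\setminus\{1\}$, and integers $k_j$ with $|F_j|/\sqrt{k_j}\to0$. The corresponding operators $T_j$ define an element of $B(\ell^2(G))^\omega$ satisfying the hypotheses of Lemma \ref{lem:Oz}. So $G$ is $C^*$-selfless.

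For the Tarski number, take $k=6$ and $F=\{f\}$ with any $f\ne1$. Associate with each $v\in G$ the two triples of arrows
$$\{(v,t_1),(v,t_2),(v,t_3)\}\quad\mbox{and}\quad\{(v,t_4),(v,t_5),(v,t_6)\}.$$
We claim that one arrow can be chosen from every triple so that all the chosen heads are distinct. For a finite family of triples, apply Lemma \ref{lem:isolated} to their union. Choose the isolated arrow from its triple, discard that triple, and continue. The claim for the whole family follows by compactness.

Let $P_i$ be the set of heads of the chosen arrows with label $t_i$. The sets $P_1,\dots,P_6$ are pairwise disjoint, and
$$G=\bigcup_{i=1}^3t_i^{-1}P_i=\bigcup_{i=4}^6t_i^{-1}P_i .$$
Hence the Tarski number of $G$ is at most $6$.
\end{proof}

\end{document}
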